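\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,left=2cm,right=2cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\G}{\mathbf G}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ori}{or}
\DeclareMathOperator{\Det}{det}

\begin{document}
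\title{\textsc{Class Number Congruences and Cohomology}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11R42; Secondary: 11R33, 11R29, 11R34, 11F75}
\begin{abstract}
We prove the equivariant Tamagawa number conjecture at $s=0$ for every $S_3$-extension of number fields $L/k$ such that $3$ is unramified in $L$. Nothing is assumed on the signature or on the class groups. For arbitrary Galois groups we deduce the congruences modulo $3$ which refine the Brauer--Kuroda relations. The proof compares elements of order $3$ in arithmetic subgroups of $SL_2$ and $PU_3$.
\end{abstract}
\maketitle

\section{Introduction}
Let $L/k$ be a Galois extension of number fields with group $G$. A linear relation between permutation characters of $G$ gives, after Brauer and Kuroda, a relation between class numbers and regulators of intermediate fields. The regulators can then be traded for invariants of the $\Z[G]$-module $\OO_L^\times$ (see \cite{Bar}). For instance, let $G$ be dihedral of order $2q$ with $q$ odd, let $F/k$ be the quadratic subextension and let $K=L^H$ with $|H|=2$. Then
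\begin{equation}\label{eq:CN}
\frac{h_Lh_k^2}{h_Fh_K^2}=\frac{|\widehat H^0(G,\OO_L^\times)|}{|\widehat H^{-1}(G,\OO_L^\times)|}\,
\frac{|\widehat H^{-1}(H,\OO_L^\times)|}{|\widehat H^0(H,\OO_L^\times)|}.
\end{equation}
This formula is due to Caputo and Nuccio \cite{CN}. Caputo \cite{Cap} has recently derived it from a general cohomological expression for regulator constants.

The complete link between units, class groups and $L$-values is expected to be the equivariant Tamagawa number conjecture of Burns and Flach for $h^0(\operatorname{Spec}L)$. It asserts the vanishing of an element $T\Omega(L/k)\in K_0(\Z[G],\R)$, built from a Tate sequence, the Dirichlet regulator and the leading terms at $0$ of Artin $L$-functions (see \cite{BF01,Bur,BB}). Besides equalities such as \eqref{eq:CN}, it predicts congruences. Let $W$ be a virtual permutation character of $G$ which vanishes on the elements of order prime to $3$. Then $T\Omega(L/k)$ determines a sign $\tau_k(W)\in\F_3^\times$, which compares the prime-to-$3$ part of the corresponding product of class numbers with a determinant of units in Galois cohomology.

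The main result of this paper is that, for \emph{any} $G$ and \emph{any} such $W$,
\begin{equation}\label{eq:main1}
\tau_k(W)=1\qquad\text{if $3$ is unramified in $L/\Q$.}
\end{equation}
For the smallest dihedral group this is the whole conjecture:
\begin{equation}\label{eq:main2}
T\Omega(L/k)=0\qquad\text{if $G\cong S_3$ and $3$ is unramified in $L/\Q$}
\end{equation}
(see Theorems \ref{th:main} and \ref{th:all}). We also obtain the $3$-part of the conjecture for $S_4$ and $S_5$.

The conjecture is known for abelian extensions of $\Q$ \cite{BG,Fla}, at many primes for abelian extensions of imaginary quadratic fields \cite{Ble,BH}, and on minus parts of abelian CM extensions \cite{BBDS,DKS}. For totally real $L$ there are results assuming Leopoldt's conjecture \cite{JN20}. All of these rest on special units or on $L$-values of totally real fields. Over a general base field, the results we know of concern the cases where the conjecture reduces to the analytic class number formula. For $S_3$ this happens at every prime except $3$, as shown by Johnston and Nickel \cite{JN16}. The $3$-part is a genuine congruence. We prove it over fields of any signature, for which no Euler system or $p$-adic $L$-function is available in general.

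In Section \ref{sec:zeta} we define $\tau_k(W)$ and express it in terms of algebraic tori. Section \ref{sec:res} contains the topological tool, a residue formula. It says that the contributions of the elements of order $3$ of an arithmetic group add up to the contribution of the cusps. Each element contributes a determinant of units of its centraliser, and the number of conjugacy classes is a class number. We also construct homology classes on Bruhat--Tits buildings which keep these determinants nonzero, however large the $3$-class groups are.

The formula is applied twice. In Section \ref{sec:refl} the group is $SL_2$, and we get a congruence between the class numbers of $k$ and $k(\mu_3)$, of the kind found by Ankeny, Artin and Chowla \cite{AAC} for quadratic fields. It allows us to replace $W$ by its twist $W\omega$ by the character of $k(\mu_3)/k$. In Section \ref{sec:dihedral} the group is $PU_3$, which contains the two tori compared by $W\omega$. This proves \eqref{eq:main2} up to one absolute sign and some signs depending only on local fields. In the last section we evaluate those signs on examples covered by \cite{Ble,BH} and \cite{BBDS,DKS}.

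Several ingredients have a history. Relations between torsion elements, cusps and class numbers of totally real fields go back to Hirzebruch \cite{Hir} and Brown \cite{Bro}. Smith theory on arithmetic manifolds is the subject of \cite{TV}. Our local classes are modelled on the Euler--Poincar\'e functions of Kottwitz \cite{Kot} and on the extensions of the Steinberg representation used by Spie\ss{} \cite{Spi}. Selmer groups are killed by transverse local conditions, as in \cite{MR}.

\section{Leading terms modulo $3$}\label{sec:zeta}
In this section we fix notation and translate the conjecture into a statement on determinants. We write $\F=\F_3$ and $\omega$ for the character of $k(\mu_3)/k$. A quadratic character $\chi$ gives a module $\F(\chi)$, and $\chi_v$ is its restriction to the decomposition group $G_v$. The letter $S$ denotes a finite set of places containing those above $3\infty$ and those ramified in the objects considered, and $\OO=\OO_{k,S}$. We use Poitou--Tate duality, the Euler characteristic formula and the Greenberg--Wiles formula as in \cite[Chapter VIII]{NSW}.

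Fix an isomorphism $\C\cong\C_3$. The image of $T\Omega(L/k)$ in $K_0(\Z_3[G],\C_3)$ is represented by a homomorphism $\lambda$ from the virtual characters of $G$ to $\C_3^\times$. It is unique up to the homomorphisms $\chi\mapsto\Det_\chi(x)$ with $x\in\Z_3[G]^\times$. Its class is compatible with induction and inflation \cite{BF01,BB}. By the class number formula, $\lambda$ maps permutation characters to $\Z_3^\times$.

\begin{definition}
A $3$-relation is a virtual permutation character $W$ which vanishes on the elements of order prime to $3$. For such $W$ we set $\tau_k(W)=\lambda(W)\bmod 3\in\{\pm1\}$.
\end{definition}

This is well defined, because $\Det_W(x)\bmod 3$ depends only on composition factors modulo $3$. The $3$-relations form an ideal in the ring of virtual permutation characters, and $\tau_k(\Ind_{k'}^kW)=\tau_{k'}(W)$. For an $S_3$-extension $L/k$, with quadratic subfield $F$ and a cubic subfield $K$, we have the $3$-relation
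\[
W_L=\Ind_K^k1-1-\Ind_F^k1 .
\]

\begin{lemma}\label{lem:tau}
\begin{enumerate}
\item If $k'/k$ is cyclic cubic, then $\tau_k(\Ind_{k'}^k1-3)=1$, and $\tau_{k'}(W)=\tau_k(W)$ for every $3$-relation $W$ over $k$.
\item If $G\cong S_3$, then $T\Omega(L/k)=0$ if and only if $\tau_k(W_L)=1$.
\item If $k=\Q$ and $F=\Q(\sqrt{-2})$, then $\tau_k(W_L)=1$. If $L$ is totally real and $\epsilon$ is the character of a totally imaginary quadratic extension of $k$, then $\tau_k(W_L\epsilon)=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group rings of $C_3$ and $S_3$ have trivial class group. In these cases $T\Omega$ itself is therefore represented by some $\lambda\in K_1(\R[G])$, and $\lambda=\pm1$ on permutation characters by the class number formula.

For a cubic character $\chi$ we get $\lambda(\chi+\bar\chi-2)=|\lambda(\chi)|^2=1$. By Mackey's formula, $\tau_k$ is then trivial on the ideal generated by $\Ind_{k'}^k1-3$. This gives (1).

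For $S_3$, $\lambda$ is a triple of signs, whose product is $\tau_k(W_L)$. The unit $-1$ and a transposition have reduced norms $(-1,-1,1)$ and $(1,-1,-1)$. These generate the triples with product $1$, whence (2).

Finally $W_L=\Ind_F^k(\chi-1)$, where $\chi$ is a cubic character of $F$. The $3$-part of the conjecture holds for abelian extensions of an imaginary quadratic field in which $3$ splits \cite[Theorem B]{BH}. It also holds on the odd characters of abelian CM extensions of totally real fields \cite{BBDS,DKS}. Applied over $F$, these results give $\lambda(\chi)\equiv\lambda(1)$ and $\lambda(\chi\epsilon)\equiv\lambda(\epsilon)$ respectively, modulo the maximal ideal.
\end{proof}

All determinant lines below are $\Z/2$-graded and are permuted according to the Koszul rule, which is also the rule obeyed by products in homology. For a real vector space $V$, $\ori(V)$ is the $\F$-line of orientations, in degree $\dim V$. We call a sign or an isomorphism \emph{local} if it depends only on the given objects over $k_v$. Local signs and absolute constants will never be computed directly. For this reason the sign conventions for regulators, local invariants and inverses of lines play no role.

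For a finite Galois module $M$ over $\F$, put $Y_v(M)=M(-1)_{G_v}$, which is $H^2(k_v,M)$ for finite $v$, and
\[
\Delta(M)=\Det^{-1}R\Gamma(\OO,M)\otimes\bigotimes_{v\mid\infty}\Det^{-1}Y_v(M).
\]
This line has degree $0$. It is multiplicative in exact sequences and compatible with Shapiro's lemma.

Let $T$ be a torus whose cocharacter group $X_*$ has a virtual permutation character, and put $\A_v=(X_*)_{G_v}\otimes\R$. The group $T(k_v)$ acts on $\A_v$ by translations, through the logarithm of the absolute value. The same formula as above defines $\Delta(X_*\otimes\Z_3(1))$. After tensoring with $\Q_3$, Kummer theory and local invariants express this line in terms of $T(\OO)$ and the groups $(X_*)_{G_v}$. The regulator and the leading term $L_S^*(0,T)$ then single out an element $z(T)$. By the definition of $T\Omega$ (see \cite{BF98,Bur}), $\lambda(X_*)$ is the ratio of $z(T)$ to the basis given by a trivialisation of the corresponding determinant over $\Z_3[G]$. In particular $z(T)$ is a basis, and we write $\bar z(T)\in\Delta(T[3])$ for its reduction.

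Bases coming from $\Z_3[G]$ are multiplicative in exact sequences. Hence, if $T[3]$ and $T'[3]$ have filtrations with identified graded pieces and $W$ is the difference of the characters of $T$ and $T'$, then
\begin{equation}\label{eq:ratio}
\bar z(T)=\tau_k(W)\,\bar z(T').
\end{equation}

For example, $z(\Gm)$ is $-h_{k,S}/w_k$ times the exterior product of a positively oriented system of fundamental $S$-units. We need the analogue for anisotropic tori. Suppose that the $3$-primary torsion of $U=T(\OO)$ is generated by an element $\gamma$ of order $3$. Let $w=|U_{\rm tors}|$ and let $e_1,\dots,e_r$ be fundamental units. They orient $\A=\prod_{v\in S}\A_v$, and we put
\[
[U]=(\gamma\wedge e_1\wedge\dots\wedge e_r)\otimes\ori(e_1,\dots,e_r)^{-1}\in\Det(U/3)\otimes\bigotimes_{v\in S}\ori(\A_v)^{-1}.
\]

\begin{lemma}\label{lem:zeta}
Let $T$ and $\gamma$ be as above, with $T$ anisotropic at some place of $S$, and let $M=T[3]$. Suppose that $H^1(k_v,T)$ has order $3$ for $v$ in a subset $\Sigma\subset S$, and order prime to $3$ for the other $v\in S$. Suppose also that
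\[
H^2(\OO,M)\xrightarrow{\ \sim\ }\bigoplus_{v\in S}H^2(k_v,M),\qquad H^1(\OO,M)\twoheadrightarrow\bigoplus_{v\in\Sigma}H^1(k_v,T).
\]
Let $h$ be the order of the kernel of $H^1(\OO,T)\to\bigoplus_{v\in\Sigma}H^1(k_v,T)$. Then
\[
\Delta(M)=\langle\gamma\rangle^{-1}\otimes\Det(U/3)\otimes\bigotimes_{v\in S}\bigl(\Det H^1(k_v,T)[3]\otimes\Det^{-1}Y_v(M)\bigr).
\]
There are local identifications of the factor at $v$ with $\ori(\A_v)^{-1}$ for which
\[
\bar z(T)=\frac{3h}{w}\,\gamma^{-1}\otimes[U].
\]
\end{lemma}
\begin{proof}
The Kummer sequence embeds $H^1(\OO,T)/3$ in $H^2(\OO,M)$, and makes $H^1(\OO,M)$ an extension of $H^1(\OO,T)[3]$ by $U/3$. So the hypotheses imply that the $3$-part of $H^1(\OO,T)$ is $\bigoplus_{\Sigma}H^1(k_v,T)$. This gives the first formula.

That $3$-part is also the torsion of $H^2(\OO,X_*\otimes\Z_3(1))$. Thus the map from this group to the sum of the local $H^2$'s is bijective on torsion and modulo $3$, and hence is bijective.

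The class number formula for tori \cite[Corollary 5.6]{Tra} reads
\[
|L_S^*(0,T)|=|H^1(\OO,T)|\,R_{T,S}/w=3^{|\Sigma|}h\,R_{T,S}/w .
\]
In general one has to divide by the order of the kernel of $H^1(\OO,\widehat T)\to\prod_SH^1(k_v,\widehat T)$. This kernel is trivial here, since $H^1(\widehat T)=H^0(\widehat T\otimes\Q/\Z)$ over a field where $T$ is anisotropic. The leading term is positive, since those of Dedekind zeta functions are negative and $X_*$ does not contain the trivial character.

Finally, a perfect complex over $\Z_3$ is the sum of its shifted cohomology groups. Each summand $\Z/3$ changes the integral structure of the determinant by $3^{\pm1}$. Modulo $3$ it contributes two lines, identified by the Bockstein map. The summand $\langle\gamma\rangle$ of $H^1$ gives $\gamma^{-1}\otimes\gamma$ and the factor $3$. The summands of $H^2$ cancel $3^{|\Sigma|}$, and their Bockstein maps are local.
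\end{proof}

\section{Residues of elements of order $3$}\label{sec:res}
In this section all groups are regarded as discrete. If $\Gamma$ acts on a finite-dimensional locally compact polyhedron $X$, we write
\[
H_j^\Gamma(X)=H^{-j}\bigl(\Gamma,C^{\rm lf}_*(X,\F)\bigr)
\]
for equivariant Borel--Moore homology, where $C_*^{\rm lf}$ denotes locally finite chains. It is a module over $H^*(\Gamma,\F)$. It has external products, proper push-forward and restriction to open sets. If the action is proper and the stabilisers have order prime to $3$, it is the Borel--Moore homology of $\Gamma\backslash X$. If this quotient is also compact, a class in $H_0^\Gamma(X)$ has a degree, in which a point $x$ counts $1/|\Gamma_x|$. Restriction to a subgroup of finite index multiplies the degree by the index.

Let $C=\langle\gamma\rangle$ have order $3$ and let $H=\Lambda\times C$, with $\Lambda$ free abelian of finite rank. Let $\varepsilon\in\Hom(H,\F)$ satisfy $\varepsilon(\gamma)=1$ and $\varepsilon(\Lambda)=0$, and let $u=\beta\varepsilon$ be its Bockstein. Then
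\[
H^*(H,\F)=\textstyle\bigwedge^*\Hom(H,\F)\otimes\F[u],\qquad \beta x=x(\gamma)u\quad\text{for }x\in\Hom(H,\F).
\]
If $H$ acts on $X$, the map $H_*^H(X^\gamma)\to H_*^H(X)$ becomes bijective after inverting $u$. Indeed $C$ acts freely on $X\smallsetminus X^\gamma$, whose equivariant homology is therefore bounded. So every class has a \emph{localisation} in $H^H_*(X^\gamma)[u^{-1}]$. Localisation commutes with the operations listed above and with homomorphisms $H'\to H$ preserving $\gamma$.

Now let $\Gamma$ act properly and cocompactly on a pair $(\overline X,\partial X)$, and put $X=\overline X\smallsetminus\partial X$. We assume that $\Gamma$ has a torsion-free normal subgroup $\Gamma_0$ whose index is finite and not divisible by $9$. We also assume that each $\gamma\in\Gamma$ of order $3$ has no fixed point on $\partial X$, and that its centraliser $U$ is finitely generated and abelian.

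Let $c\in H_1^\Gamma(X)$. Choose a complement $\Lambda$ of $U_{\rm tors}$ in $U$, and push the localisation of $c$ forward from $\Lambda\backslash X^\gamma$ to a point. We get a multiple of $\varepsilon u^{-1}$. We define $\res_\gamma(c)$ as its coefficient, divided by $[U:\Lambda\times C]$. Note that $\res_{\gamma^{-1}}=\res_\gamma$.

\begin{proposition}\label{prop:res}
With an absolute sign, we have
\[
\sum_\gamma\res_\gamma(c)=\pm\deg(\partial c),
\]
where $\gamma$ runs over the conjugacy classes of elements of order $3$.
\end{proposition}
\begin{proof}
Let $\Gamma_1$ be the preimage of a Sylow $3$-subgroup of $\Gamma/\Gamma_0$. Replacing $\Gamma$ by $\Gamma_1$ multiplies the right-hand side by the index. The class of $\gamma$ splits into classes indexed by the $U$-orbits on $(\Gamma/\Gamma_1)^\gamma$, and each residue is multiplied by the length of the orbit. The number of fixed points is congruent to the index, so the left-hand side is multiplied by the index too.

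If $\Gamma_1=\Gamma_0$, both sides vanish. So assume $\Gamma/\Gamma_0=C$, and let $Y=\Gamma_0\backslash\overline X$. The set $Y^C$ is the disjoint union of the $\Lambda\backslash X^\gamma$, over the half of the classes $\gamma$ which map to a given generator of $C$. Since $C$ acts freely on $\partial Y$, there is an equivariant map from $\partial Y$ to the unit sphere of $\C^N$ for large $N$. It extends to a map from $Y$ to the ball. Pushing $c$ forward, we are reduced to the ball. Its group $H_1^C$ is spanned by $\varepsilon u^{N-1}\cap[\C^N]$, which localises to $\varepsilon u^{-1}$ and whose boundary is the class of a point of the lens space.
\end{proof}

We shall take for $\Gamma$ an $S$-arithmetic subgroup of a group $\G$ of rank at most one over $k$, and $X=\prod_{v\in S}X_v$. For $v\mid\infty$, $X_v$ is the symmetric space. For finite $v$, it is a polyhedron on which the locally compact group $\G(k_v)$ acts properly and cocompactly. The Borel--Serre bordification of the archimedean factor provides $\overline X$ (see \cite{BS}). The class $c$ will be a product of classes $c_v\in H_*^{\G(k_v)}(X_v)$, capped with a cohomology class of $\Gamma$.

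Let $\gamma\in\G(k_v)$ be regular of order $3$, with connected centraliser $T$. In all our examples, either $X_v^\gamma=\A_v$, or $X_v^\gamma$ is compact and $\A_v$ is a point. So, for any homomorphism $H=\Lambda\times C\to T(k_v)$ preserving $\gamma$, the localisation of $c_v$ pushes forward to $b\cap[\A_v]$, with $b\in H^*(H,\F)[u^{-1}]$. The exterior degrees occurring in $b$ all have the same parity. We call the part of exterior degree $0$ or $1$ the \emph{leading term}. By naturality in $H$, it is a power of $u$ times a constant or a homomorphism $T(k_v)\to\F$.

Suppose that the product of the leading terms and of the cohomology class is $u^{-1}b$, where $b$ has the top exterior degree $\dim U/3$. Then the other terms contribute nothing, and
\begin{equation}\label{eq:res}
\res_\gamma(c)=\frac3w\,\bigl\langle b\otimes[\A],[U]\bigr\rangle .
\end{equation}
This has the same shape as the formula in Lemma \ref{lem:zeta}. We now construct the local classes. We write $q$ for the order of the residue field and $T^0$ for the maximal compact subgroup of $T(k_v)$.

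\begin{lemma}\label{lem:local}
Let $\G$ be $SL_2$ or a form of $PGL_3$ over $k_v$.
\begin{enumerate}
\item Let $v\mid\infty$. The fundamental class of $X_v$ has leading term $\pm u^{-d/2}$, where $d$ is the codimension of $\A_v$. If $T(k_v)$ is compact, its cap product with the Euler class of $X_v$ has leading term $1$.
\item Suppose that the building is a tree and that $T(k_v)$ is compact. Let $X_v$ be the discrete set of vertices and edges. The $0$-cycle with coefficients $(-1)^{\dim}$ has leading term $1$.
\item Let $q\equiv1\pmod 3$, and let $\G$ be $SL_2$ or the group $PU_3$ of a quadratic field extension of $k_v$. Let $X_v$ be the tree. Every homomorphism $\ell:T(k_v)\to\F$ is the leading term of a class $c_\ell\in H_0^{\G(k_v)}(X_v)$. For $SL_2$, the restriction of $c_\ell$ to a Borel subgroup $B\supset T(k_v)$ is $\ell\cap\mu$. Here $\mu$ is the sum of all edges, and these edges and $\A_v$ are oriented towards the end fixed by $B$.
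\item Let $q\equiv-1\pmod3$ and $\G=PGL_3$. Let $X_v$ be the building. The sum of the chambers, oriented by the cyclic order of the types, is a class in $H_2^{\G(k_v)}(X_v)$. If $\det\gamma$ is not a cube, then $T(k_v)$ is compact and the leading term is $\pm u^{-1}$. Otherwise $\A_v$ is a line and the leading term is $\ell u^{-1}$, with $\ell|_{T^0}\ne0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) and (2) we can take $H=C$. Then (1) is the self-intersection formula. In (2) we get the Euler characteristic of the fixed subtree, which is finite and nonempty.

In (3), $\gamma$ lifts to an element of order $3$ of $SL_2(k_v)$ or $SU_3(k_v)$. For $SU_3$ this holds because the centre has trivial Galois cohomology. The eigenvalues lie in $k_v$, so $T$ lies in a Borel subgroup. The fixed set of $\gamma$ is the apartment $\A_v$, as $3\nmid q$ (see \cite{PY}). The group $T(k_v)/3$ has dimension $2$, and the Weyl group acts on the line $T^0/3$ by $-1$.

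The sum of the vertices of one type has as leading term a nonzero homomorphism which is trivial on $T^0$. Next, extend a nonzero $x:T^0\to\F$ to the stabiliser of an edge of $\A_v$. That stabiliser has index prime to $3$ in the stabilisers of the two vertices, which contain reflections. So the vertex stabilisers have no continuous character of order $3$, and both transfers of $x$ vanish. Hence the class $x\cap[\text{edge}]$ on the union of the open edges extends to the tree. Restricting to one open edge of $\A_v$, we see that its leading term is $\pm x$ on $T^0$. Linear combinations of these two classes give every $\ell$.

For $SL_2$, the chain $\mu$ is a cycle because $q\equiv1$. The stabilisers of cells in $B$ are extensions of $T^0$ by uniquely $3$-divisible abelian groups, and the indices between them are powers of $q$. Thus cap product with $\mu$ is an isomorphism $H^1(T(k_v),\F)\to H_0^B(X_v)$. The leading term of $\mu$ is $1$, as one sees on an open edge. This proves the last assertion of (3).

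In (4), the sum is a cycle because each edge lies in $q+1$ chambers. If $\det\gamma$ is not a cube, then $\gamma^{\pm1}$ is represented by the cube root of a uniformiser. It rotates a chamber and fixes only its barycentre, which gives the claim.

Otherwise $\gamma$ acts as $(1,\zeta_3)$ on $k_v\oplus k_v(\zeta_3)$, and it fixes a line of edges. A neighbourhood of an open edge of this line is the product of the edge with the cone over $\Theta=\F_{q^2}^\times/\F_q^\times$. The group $T^0$ acts through its surjection onto $\Theta$, and $\gamma$ has order $3$ in $\Theta$. Let a generator $t$ of $\Lambda=\Z$ act on the cone through a generator of $\Theta$, and on $\R$ by translation. Apply Proposition \ref{prop:res} to $\Lambda\times C$ and the class $\varepsilon\cap[\R\times\text{cone}]$. The residue is $\pm\ell(t)$. The quotient of the boundary by $\Lambda$ is a single circle on which $C$ acts freely, so the boundary term is nonzero. Hence $\ell(t)\neq0$.
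\end{proof}

\section{A reflection congruence}\label{sec:refl}
In this section $k$ is any number field in which $3$ is unramified, of degree $n=r_1+2r_2$. Let $T_\omega\subset SL_2$ be the centraliser of
\[
\gamma_0=\begin{pmatrix}1&1\\-3&-2\end{pmatrix}.
\]
It is the norm one torus of $k(\mu_3)/k$, and $\gamma_0$ identifies $T_\omega[3]$ with $\F$.

For a module $M$ with Cartier dual $M^D$, Poitou--Tate duality gives an isomorphism
\begin{equation}\label{eq:PT}
\Delta(M)\otimes\Delta(M^D)^{-1}\cong\bigotimes_{v\in S}D_v(M).
\end{equation}
Here $D_v(M)=\Det^{-1}R\Gamma(k_v,M)$ for finite $v$, and $D_v(M)=\Det^{-1}Y_v(M)\otimes\Det Y_v(M^D)$ for infinite $v$. It is compatible with exact sequences and with Shapiro's lemma.

Put $N_v=\Det_\F(\OO_v/3\OO_v)$ for finite $v$ and $N_v=\ori(k_v)^{-1}$ for infinite $v$. A $\Z$-basis of $\OO_k$ defines an element $d(k)\in\bigotimes_SN_v$, which does not depend on the basis. We set
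\[
\rho_S(k)=\bar z(\Gm)\otimes\bar z(T_\omega)^{-1}\otimes d(k)\in\bigotimes_{v\in S}\bigl(D_v(\mu_3)\otimes N_v\bigr).
\]
Each factor on the right has even degree.

\begin{theorem}\label{th:refl}
There are an absolute constant $\kappa=\pm1$ and local isomorphisms $\epsilon_v:D_v(\mu_3)\otimes N_v\to\F$ such that, for all $k$ and $S$,
\[
\Bigl(\bigotimes_{v\in S}\epsilon_v\Bigr)\bigl(\rho_S(k)\bigr)=\kappa .
\]
\end{theorem}
\begin{proof}
We extend scalars to $\overline\F$. Let $J$ be the set of the $n$ ring homomorphisms $\sigma:\OO_k\to\overline\F$. Choose $I\subset J$ with $|I|=r_1+r_2-1$, so that $|J\smallsetminus I|=r_2+1$.

\emph{Local conditions.} Let $v\mid3$ and let $\sigma$ lie over $v$. On $\OO_v^\times$ define $\log_\sigma(a)=\sigma((a^{q-1}-1)/3)$. Let $\mathcal I_v\subset SL_2(\OO_v)$ be the upper triangular Iwahori subgroup. On its pro-$3$ radical, applying $\sigma$ to the upper right entry gives a character $\nu_\sigma$. Up to $\pm1$, $T_\omega(k_v)$ lies in this radical. So $\nu_\sigma$ induces a linear form $\nu'_\sigma$ on $T_\omega(k_v)/3=H^1(k_v,\F)$, with $\nu'_\sigma(\gamma_0)=1$.

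The local pairing between $a\in\OO_v^\times$ and $t\in T_\omega(k_v)$ is
\begin{equation}\label{eq:symbol}
\langle a,t\rangle=\pm\sum_{\sigma\mid v}\log_\sigma(a)\,\nu'_\sigma(t),
\end{equation}
with an absolute sign. Indeed the cubic Hilbert symbol of $k_v(\zeta_3)$ satisfies the classical formula $(1+3x,\,1+(\zeta_3-1)y)=\zeta_3^{\pm\operatorname{Tr}(\bar x\bar y)}$.

Let $\mathcal L_v\subset H^1(k_v,\mu_3)$ be the common kernel of $\ord_v$ and the $\log_\sigma$ with $\sigma\in I$. By \eqref{eq:symbol}, $\mathcal L_v^\perp$ is the common kernel of the $\nu'_\sigma$ with $\sigma\notin I$.

Let $S$ consist of the places above $3\infty$ and of a set $S'$ of primes with $q\equiv1\pmod 3$. For $v\in S'$ choose a nonzero $\ell_v:k_v^\times\to\F$, and put $\mathcal L_v=\ker\ell_v$. A choice of $\zeta_3\in k_v$ identifies $T_\omega$ with $\Gm$. The local pairing then becomes the Hilbert symbol, which is alternating, so $\mathcal L_v^\perp=\ker\ell_v$ too.

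By the Greenberg--Wiles formula, the dimensions of the Selmer groups of $(\mu_3,\mathcal L)$ and $(\F,\mathcal L^\perp)$ differ by $|J\smallsetminus I|-r_2-1=0$. If they are nonzero, Chebotarev's theorem gives a prime with $q\equiv1$ at which a class of each is nonzero. Adding it to $S'$, with $\ell_v$ not proportional to $\ord_v$, lowers both dimensions by one. So we may assume that both Selmer groups vanish. Then the Poitou--Tate sequence breaks into short exact sequences, and
\begin{equation}\label{eq:charts}
H^1(\OO,\mu_3)\cong\bigoplus_vH^1(k_v,\mu_3)/\mathcal L_v,\qquad H^1(\OO,\F)\cong\bigoplus_v\mathcal L_v^* .
\end{equation}
Moreover Lemma \ref{lem:zeta} applies to $T_\omega$, with $\Sigma=\emptyset$. The class number $h'$ of $\OO'=\OO_k[1/S']$ is prime to $3$.

\emph{The class.} Let $\Gamma=SL_2(\OO)$. For $v\mid\infty$ let $c_v$ be the fundamental class, and for $v\in S'$ let $c_v=c_{\ell_v}$. For $v\mid3$ take $X_v=SL_2(k_v)/\mathcal I_v$ and
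\[
c_v=\prod_{\sigma\mid v,\ \sigma\in I}\beta\nu_\sigma\prod_{\sigma\mid v,\ \sigma\notin I}\nu_\sigma .
\]
This is a cohomology class of $\mathcal I_v$, because $\operatorname{diag}(a,a^{-1})$ multiplies it by $\prod_{\sigma\mid v}\sigma(a)^2=1$. By Shapiro's lemma it is a class on $X_v$. The product $c$ of all the $c_v$ has homological degree $2r_1+3r_2-n-|I|=1$. For $\Gamma_0$ we take the principal congruence subgroup at a prime of large residue characteristic with $q^2\not\equiv1\pmod9$.

\emph{Residues.} Since $SL_2$-torsors over $\OO$ are trivial, the conjugacy classes of elements of order $3$ correspond to the elements $x\in H^1(\OO,T_\omega)$. At real places and at places above $3$, the image $x_v\in H^1(k_v,T_\omega)$ is a sign. It is trivial at all other places, and $\prod x_v=1$ by reciprocity.

At a real place, changing $x_v$ reverses the rotation and so changes the sign of the leading term. At $v\mid 3$, the element $\gamma_0$ generates the maximal order of a ramified quadratic extension. So it has exactly one fixed point in $X_v$, at which $c_v$ restricts to a power of $u$ times $\prod_{\sigma\notin I}\nu'_\sigma$. The other local class is obtained by conjugating with $\operatorname{diag}(a,1)$, for a non-square unit $a$. This multiplies $c_v$ by $\prod_{\sigma\mid v}\sigma(a)=-1$.

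Therefore all the residues are equal. By \eqref{eq:res} and Lemma \ref{lem:zeta},
\begin{equation}\label{eq:links}
\sum_\gamma\res_\gamma(c)=\Bigl(\bigotimes_v\phi'_v\Bigr)\bigl(\bar z(T_\omega)\bigr).
\end{equation}
Here $\phi'_v$ is the local functional made of the orientation of $\A_v$ and of the forms $\ell_v$ or $\nu'_\sigma$, $\sigma\notin I$.

\emph{Cusps.} By strong approximation we can drop the $X_v$ with $v\mid3$, and replace $\Gamma$ by the subgroup of $SL_2(\OO')$ of matrices which are upper triangular modulo $3$. If a cusp does not reduce to $\infty$ at some $v\mid3$, its stabiliser has order prime to $3$ modulo $v$, and $c_v$ restricts to zero.

There are $h'$ other cusps. Each is moved to $\infty$ by an element of $SL_2(k)$ lying in every $\mathcal I_v$. Its stabiliser then becomes an extension of $\OO'^\times$ by $\mathfrak a^{-2}$, where $\mathfrak a$ is an ideal of $\OO'$ prime to $3$. On upper triangular matrices $\beta\nu_\sigma=\pm\log_\sigma\cup\,\nu_\sigma$. To see this, lift $\nu_\sigma$ by means of the function $\left(\begin{smallmatrix}a&b\\0&a^{-1}\end{smallmatrix}\right)\mapsto ab$, which is a cocycle for the character $a^2$. At $v\in S'$ the class is $\ell_v\cap\mu$, by Lemma \ref{lem:local}(3).

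Pass to the subgroup of index $w_k$ lying over a free complement of the roots of unity. The boundary component maps to the real torus defined by the logarithms of the units of $\OO'$. The classes $\log_\sigma$ ($\sigma\in I$) and $\ell_v$ come from this torus, and their number is its dimension. So capping with their product gives a determinant of units times a generic fibre.

By strong approximation that fibre is $(k\otimes\R)/\mathfrak b$, where the ideal $\mathfrak b$ of $\OO_k$ is a square times a product of powers of primes of $S'$. Thus $N\mathfrak b\equiv1\pmod3$, and the integral of $\prod_J\nu_\sigma$ over the fibre is the value of $\bigwedge_J\sigma$ on $d(k)$. Summing over the cusps gives the factor $h'/w_k$. This is the factor obtained by applying the $\ord_v$ with $v\mid3$ to $\bar z(\Gm)$. Hence, up to an absolute sign,
\begin{equation}\label{eq:cusps}
\deg(\partial c)=\Bigl(\bigotimes_v\phi_v\Bigr)\bigl(\bar z(\Gm)\otimes d(k)\bigr),
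\end{equation}
with local functionals $\phi_v$. Both $\phi_v$ and $\phi'_v$ have the parity of $c_v$.

\emph{Comparison.} Under \eqref{eq:charts}, the degree one part of \eqref{eq:PT} is the product of the tautological maps $\Det\mathcal L_v\otimes\Det(H^1/\mathcal L_v)\cong\Det H^1(k_v,\mu_3)$. The other parts are given by localisation and local duality. Proposition \ref{prop:res}, with \eqref{eq:links} and \eqref{eq:cusps}, therefore gives the formula of the theorem for our set $S$, with $\epsilon_v=\phi_v/\phi'_v$. It remains to remove the choices.

At $v\mid3$, $\epsilon_v$ is the product of $\ord_v\otimes\operatorname{inv}_v^{-1}$ and of one even factor for each $\sigma\mid v$. That factor is $\pm\log_\sigma\otimes\,\sigma$: directly if $\sigma\in I$, and by \eqref{eq:symbol} if $\sigma\notin I$. The sign depends only on which case occurs. Since $|J\smallsetminus I|=r_2+1$, a discrepancy between the two signs can be absorbed in $\kappa$ and in the $\epsilon_v$ at complex places.

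At $v\in S'$, $\epsilon_v$ takes a fixed value on $e\wedge f$, where $\ell_v(e)=1$, $\ell_v(f)=0$ and $\langle f,e\rangle=1$. So it is given by the Hilbert symbol and does not depend on $\ell_v$.

Finally, let $v\notin S$. The localisation sequences show that $\rho_{S\cup\{v\}}$ is $\rho_S$ times a local element. Let $\epsilon_v^{\rm ur}$ map that element to $1$. Given $v$ with $q\equiv1$, we can choose $S'$ avoiding $v$. The argument then applies both to $S'$ and to $S'\cup\{v\}$, with $\ell_v=\ord_v$. Hence $\epsilon_v=\epsilon_v^{\rm ur}$. Taking $\epsilon_v^{\rm ur}$ at all $v\nmid3\infty$, we get the formula for every $S$.
\end{proof}

\section{The dihedral case}\label{sec:dihedral}
In this section $L/k$ is an $S_3$-extension with $3$ unramified in $L$. Let $\eta$ be the character of $F/k$, let $\theta=\eta\omega$, and let $E/k$ be the quadratic extension defined by $\theta$. The characters $\omega_v$ and $\theta_v$ are nontrivial for $v\mid3$.

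Put $Z=\F(\eta)$, so that $Z^D=\F(\theta)$. The algebra of functions on $Z$ is $k\times F$. The field $K$ is its twist by a nonzero class $\xi\in H^1(k,Z)$, where $Z$ acts on itself by translations.

Let $\Sigma$ be the set of places with decomposition group $S_3$. At such a place $q\equiv-1\pmod3$ and $\theta_v=1$. The completion of $L$ is $k_v(\mu_3,\sqrt[3]{\varpi_v})$, so it is determined by $k_v$. We call $L/k$ \emph{reduced} if $L/F$ is split above $3$ and unramified outside $\Sigma$. In that case $\xi_v=0$ for $v\mid3\infty$, and for every $v\notin\Sigma$ with $\eta_v\neq1$.

\begin{proposition}\label{prop:untwist}
There are local signs $s_1(k_v)$ such that, if $L/k$ is reduced,
\[
\tau_k(W_L)=\kappa\,\tau_k(W_L\omega)\prod_{v\in\Sigma}s_1(k_v).
\]
\end{proposition}
\begin{proof}
Let $S$ consist of the places above $3\infty$ and the ramified places. Translations act trivially on the graded pieces of the augmentation filtration of $\F[Z]$. So the permutation modules of $K$ and $k\times F$ have the same graded pieces, and the lines containing $\rho_S(K)$ and $\rho_S(k)\otimes\rho_S(F)$ are identified. For the factors $N_v$ we use that translations are even permutations. This identifies the top exterior powers of $K$ and $k\times F$ over $\Q$, and the two integral structures differ by $\prod_{\Sigma}Nv$. By \eqref{eq:ratio},
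\[
\rho_S(K)=\tau_k(W_L)\,\tau_k(W_L\omega)^{-1}\prod_{v\in\Sigma}Nv\cdot\rho_S(k)\otimes\rho_S(F).
\]
For $v\in S\smallsetminus\Sigma$ we have $\xi_v=0$. So the identification at $v$ comes from an isomorphism of $k_v$-algebras, and it respects the maps $\epsilon$. For $v\in\Sigma$ it respects them up to a local sign. Now apply Theorem \ref{th:refl} to the three fields.
\end{proof}

Let $e(k)$ be the dimension of the space of everywhere unramified classes in $H^1(k,\F(\theta))$.

\begin{theorem}\label{th:unitary}
There are local signs $s_2(k_v)$ such that, if $L/k$ is reduced and $r_2(k)\geq|\Sigma|+e(k)$, then
\[
\tau_k(W_L\omega)=\prod_{v\in\Sigma}s_2(k_v).
\]
\end{theorem}
\begin{proof}
\emph{The group.} Let $\G=PU_3$ be the group of the hermitian trace form on $E\otimes(k\times F)$. The centre of $SU_3$ is isomorphic to $Z$. So $\G$ and its inner forms carry connecting homomorphisms $\delta$ from their rational points to $H^1(k,Z)$.

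A nontrivial character $Z\to\mu_3$ is defined over $E$, and it is a unitary element of $E\otimes(k\times F)$. Multiplication by it gives $\gamma_0\in\G(k)$ of order $3$, with eigenvalues $1,\zeta_3,\zeta_3^2$. The centraliser of $\gamma_0$ is $T_0\rtimes Z$, where $T_0$ is a maximal torus and $Z$ acts by translations. We identify this $Z$ with the centre of $SU_3$ through the commutator with $\gamma_0$.

For $a\in H^1(k,Z)$ let $T_a$ be the twist of $T_0$ by $a$. It contains a rational point $\gamma$, corresponding to $\gamma_0$, with $\delta(\gamma)=a$. Lifting to $SU_3$ and cubing gives an exact sequence
\begin{equation}\label{eq:M}
0\to\F\xrightarrow{\ \gamma\ }M_a\to Z\to0,\qquad M_a=T_a[3].
\end{equation}
The composite $T_a(k)\to H^1(k,M_a)\to H^1(k,Z)$ is $\delta$. The cocharacters of $T_a$ have constituents $\omega$ and $\theta$ modulo $3$, so $T_a$ is anisotropic wherever $\omega_v$ and $\theta_v$ are nontrivial. The characters of $T_\xi$ and $T_0$ differ by $W_L\theta=W_L\omega$.

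\emph{The places.} The finite places of $S$ will be of three kinds:
\[
S_e:\ \omega_v\neq1,\ \theta_v\ne1;\qquad S_b:\ \omega_v=1,\ \theta_v\neq1;\qquad S_h:\ \omega_v\neq1,\ \theta_v=1 .
\]
The places above $3$ go into $S_e$, and those ramified in $F/k$ go into $S_e$ or $S_b$. By the hypothesis and Chebotarev's theorem, we can choose $S_h\supset\Sigma$ with $|S_h|=r_2$, such that no nonzero unramified class of $H^1(k,\F(\theta))$ vanishes at all of $S_h$. By duality, this gives
\begin{equation}\label{eq:H2Z}
H^2(\OO,Z)\cong\bigoplus_{v\in S_h}H^2(k_v,Z).
\end{equation}
Let $r'$ be the number of real places with $\theta_v=1$. By the Euler characteristic formula, $V=H^1(\OO,Z)$ has dimension $m=2r_2+r'$. Both facts persist when $S_b$ is enlarged.

We choose local classes according to Lemma \ref{lem:local}. At infinite places we take the fundamental class if $\theta_v=1$, and its cap product with the Euler class otherwise. At $S_e$, $S_b$ and $S_h$ we take the classes in (2), (3) and (4) respectively. Their product $c$ has degree
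\[
8r_2+5r'+2|S_h|=5m .
\]
For $v\in S_b\cup S_h$ the torus $T_0$ is quasi-trivial over $k_v$. So the leading term at $\gamma_0$ gives a linear form $\ell_v$ on $T_0(k_v)/3=H^1(k_v,M_0)$. For $v\in S_b$ this space is $H^1(k_v,\F)$, and we may choose any $\ell_v\neq0$. For $v\in S_h$, the form $\ell_v$ is nonzero on $H^1(k_v,\F)=\ker\delta=T^0/3$.

Choose also a prime $t\notin S$ of large residue characteristic, with $\eta_t\ne1$ and $q^2\not\equiv1\pmod9$. The group of points of $\G$ over its residue field has order $q^3(q^2-1)(q^3-\theta(t))$, so its Sylow $3$-subgroups have order $3$. The principal congruence subgroup at $t$ will serve as $\Gamma_0$. For odd $j$, the class $\varepsilon u^j$ of a Sylow subgroup is invariant under automorphisms. Hence it extends to a class $\alpha_j$ of degree $2j+1$ on this finite group. On the centraliser of $\gamma$, $\alpha_j$ restricts to $\ell_tu^j$, where $\ell_t$ is the character with $\ell_t(\gamma)=1$. We regard $\ell_t$ as a form on $H^1_{\rm ur}(k_t,M_a)=H^1_{\rm ur}(k_t,\F)$. As such it does not depend on $a$.

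Consider the common kernel in $H^1(\OO,\F)$ of the $\ell_v$, for $v\in S_b\cup S_h\cup\{t\}$. By the Greenberg--Wiles formula, its dimension exceeds that of the dual Selmer group in $H^1(k,\mu_3)$ by $r_2-|S_h|=0$. Since $F\neq k(\mu_3)$, a nonzero class of each group can be detected at one prime with $\omega_v=1$ and $\theta_v\neq1$. As in Section \ref{sec:refl}, we enlarge $S_b$ until both groups vanish. Then the $\ell_v$ form a basis of the dual of $H^1(\OO,\F)$, and
\begin{equation}\label{eq:H2A}
H^2(\OO,\F)\cong\bigoplus_{v\in S_b}H^2(k_v,\F).
\end{equation}

\emph{Elements of order $3$.} We let $\Gamma$ run over the automorphism groups of the $\G$-torsors over $\OO$ which are trivial at the places of $S_h$. These torsors are automatically trivial at all other places of $S$, except at the real ones with $\theta_v\ne1$. So each $\Gamma$ carries a class $c$.

The two non-regular conjugacy classes of order $3$ in $PGL_3$ are permuted by the Galois group through $\omega\theta=\eta\neq1$. So every $\gamma\in\Gamma$ of order $3$ is regular. As $3$ is invertible in $\OO$, it is conjugate to $\gamma_0$ locally for the \'etale topology. Thus pairs consisting of a torsor and a conjugacy class $\gamma$ correspond to $(T_0\rtimes Z)$-torsors. Since $Z(k)=0$, those with $\delta(\gamma)=a$ correspond to the elements of $H^1(\OO,T_a)$, subject to the condition at $S_h$. Their centralisers are $T_a(\OO)$. In particular there are finitely many pairs. No $\gamma$ lies in a rational Borel subgroup, since $T_a$ is anisotropic.

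Let $x_1,\dots,x_m$ be a basis of $V^*$ such that $x_2,\dots,x_m$ vanish on $\xi$. Through $\delta$, we regard the $x_i$ as classes in $H^1(\Gamma,\F)$. For a monomial $f$ in $m$ variables of even degree $d\leq2m-2$, put
\[
c_f=x_1\cdots x_m\; f(\beta x_1,\dots,\beta x_m)\;\alpha_{2m-1-d}\cap c .
\]
Its degree is $5m-m-2d-(4m-1-2d)=1$. If $\delta(\gamma)=a$, then $\beta x_i$ restricts to $x_i(a)u$ on the centraliser. So $\res_\gamma(c_f)=f(a)\res_\gamma(c_1)$, where $c_1$ corresponds to $f=1$. Let $R(a)$ be the sum of the $\res_\gamma(c_1)$ over all pairs with $\delta(\gamma)=a$. Replacing $\gamma$ by $\gamma^{-1}$ shows that $R(-a)=R(a)$.

\emph{The cusps contribute nothing.} Fix $v_0\mid3$, and recall that $X_{v_0}$ is discrete. Then $\deg(\partial c_f)$ is a sum of terms indexed by orbits of pairs $(B,y)$, with $B$ a rational Borel subgroup and $y\in X_{v_0}$. Each term is the degree, for the stabiliser $\Gamma_{B,y}$, of a class on the product of the face of $B$ with the other finite $X_v$. That class is equivariant under all of $\Gamma\cap B$.

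Take a large lattice in the centre of the unipotent radical of $B(k_{v_0})$, which is a line over $k_{v_0}$. Let $N'$ be its intersection with $\Gamma$. Then $\Gamma_{B,y}N'$ is a subgroup of $\Gamma\cap B$, and it contains $\Gamma_{B,y}$ with index a positive power of $3$. So the degree vanishes in $\F$.

By Proposition \ref{prop:res}, we conclude that $\sum_{a\in V}f(a)R(a)=0$. By linearity this also holds for $f=\prod_{i\geq2}(1-x_i^2)$, the characteristic function of $\{0,\xi,-\xi\}$. Therefore $R(0)+2R(\xi)=0$, that is,
\begin{equation}\label{eq:R}
R(\xi)=R(0).
\end{equation}

\emph{Evaluation.} Let $a\in\{0,\xi\}$, and put $\Sigma_0=\emptyset$ and $\Sigma_\xi=\Sigma$. We have $a_v=0$ at $t$ and at all $v\in S\smallsetminus\Sigma_a$. At those places $H^1(k_v,T_a)$ has order prime to $3$. It vanishes unless $T_a(k_v)$ is compact, and for $v\in S$ the leading term is then $1$ for every $\gamma$.

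For $v\in\Sigma_a$ we have $T_a(k_v)=K_v^\times/k_v^\times$. The group $H^1(k_v,T_a)$ has order $3$ and maps bijectively to $H^1(k_v,\G)$. The line $T_a(k_v)/3$ is spanned by $\gamma$, and $\delta(\gamma)\neq0$ at $v$. So this line is a complement of $H^1(k_v,\F)$ in $H^1(k_v,M_a)$. We extend $\ell_v$ from $H^1(k_v,\F)$ to $H^1(k_v,M_a)$ by zero on that complement.

The connecting map $V\to H^2(\OO,\F)$ of \eqref{eq:M} vanishes, by \eqref{eq:H2A} and because $H^1(k_v,Z)=0$ for $v\in S_b$. So $H^i(\OO,M_a)$ is an extension of $H^i(\OO,Z)$ by $H^i(\OO,\F)$ for every $i$. It follows that the $x_i$ and the $\ell_v$ form a basis of the dual of $H^1(\OO,M_a)$. Together with \eqref{eq:H2Z} and \eqref{eq:H2A}, this verifies the hypotheses of Lemma \ref{lem:zeta}.

This basis, the element $\gamma$ and fixed bases of the $Y_v(\F)$ and $Y_v(Z)$ define an isomorphism
\[
\phi:\Delta(M_a)=\Delta(\F)\otimes\Delta(Z)\to\F .
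\]
The basis is triangular with respect to \eqref{eq:M}, so $\phi$ does not depend on $a$.

The number of pairs with $\delta(\gamma)=a$ is the integer $h$ of Lemma \ref{lem:zeta}, and they all have the same leading terms. For each of them, the class $b$ in \eqref{eq:res} is, up to local signs, the product of the $x_i$ and of the $\ell_v$ with $v\notin\Sigma_a$. The missing forms $\ell_v$, $v\in\Sigma_a$, are those which cut out $U/3$ in $H^1(\OO,M_a)$. Each of them pairs with the basis of $Y_v(Z)$ to give a local factor of even degree. Hence Lemma \ref{lem:zeta} gives
\[
R(a)=\phi(\bar z(T_a))\prod_{v\in S}s_v(a_v),
\]
where the sign $s_v(a_v)$ depends on $a$ only through $a_v$. In the quotient $R(\xi)/R(0)$, the factors at $v\notin\Sigma$ cancel. At $v\in\Sigma$ the choices of bases and of orientation cancel, leaving a sign which depends only on $k_v$. The theorem follows from \eqref{eq:R} and \eqref{eq:ratio}.
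\end{proof}

\section{Arithmetic applications}
In this section we remove the auxiliary hypotheses of Section \ref{sec:dihedral}, whose notation we keep, and we determine the remaining signs. We use the following standard consequence of Poitou--Tate duality.
\begin{itemize}
\item[$(*)$] Let $M$ be a Galois module of order $3$. Let $\mathcal P$ be a set of primes such that each nonzero class of $H^1(k,M^D)$ is nonzero at infinitely many primes of $\mathcal P$. Then any finite family of local classes comes from a class of $H^1(k,M)$ which is unramified at all the other places outside $\mathcal P$.
\end{itemize}
By Chebotarev's theorem, $(*)$ applies to $M=\F$ and the primes with $\omega_v=1\neq\theta_v$. It also applies to $M=Z$ and the primes which split completely in $F(\mu_3)$.

\subsection{The leading term conjecture}

\begin{lemma}\label{lem:tower}
There is a tower of cyclic cubic extensions $k=k_0\subset k_1\subset\cdots$, unramified at $3$ and with the places of $\Sigma$ inert, such that $Lk_j/k_j$ is reduced and $e(k_j)\leq e(k_1)$ for all $j\geq1$.
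\end{lemma}
\begin{proof}
We construct each layer from a cubic character $\psi$, using $(*)$. We always require $\psi$ to be unramified at $3$, and unramified and nontrivial at $\Sigma$. The places which prevent $L/k$ from being reduced have $\eta_v=1$. For the first layer we require $\psi_v=\xi_v$ at those places. Then $Lk_1/k_1$ is reduced, and so are its further base changes.

It remains to construct $k'/k$ with $e(k')\leq e=e(k)$. Let $H\subset H^1(k,\F(\theta))$ be the space of unramified classes. Its dual Selmer group $H'\subset H^1(k,Z)$ has dimension at least $e$, by the Greenberg--Wiles formula. Since $\theta\ne\eta$, the extensions of $E(\mu_3)$ cut out by $H$ and $H'$ are disjoint. So we can choose a set $Q$ of $e$ primes, split completely in $E(\mu_3)$, such that $H$ and $H'$ both surject onto the sum of the unramified local groups at $Q$. Then $H$ injects into that sum. By reciprocity with $H'$, every class of $H^1(k,\F(\theta))$ which is unramified outside $Q$ lies in $H$.

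Choose $\psi$ ramified at $Q$, and otherwise only at primes with $\omega_v=1\neq\theta_v$. At the latter primes $H^1(k_v,\F(\theta))=0$. Consider the unramified classes over $k'$ which vanish at the $e$ primes above $Q$. If one of them is invariant under $\operatorname{Gal}(k'/k)$, it descends to a class over $k$ unramified outside $Q$, hence to a class of $H$. That class vanishes at $Q$, because $k'/k$ is totally ramified there. So it is zero. An $\F$-representation of a $3$-group without nonzero invariants is zero, and therefore $e(k')\leq e$.
\end{proof}

\begin{theorem}\label{th:main}
Let $L/k$ be a Galois extension of number fields with group $S_3$, and suppose that $3$ is unramified in $L/\Q$. Then $T\Omega(L/k)=0$.
\end{theorem}
\begin{proof}
Put $s=s_1s_2$, and let $k_{v,j}$ be the unramified extension of $k_v$ of degree $3^j$. We claim that
\begin{equation}\label{eq:product}
\tau_k(W_L)=\kappa\prod_{v\in\Sigma}s(k_{v,j})\qquad\text{for all sufficiently large }j.
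\end{equation}
If $k$ has a complex place, then $r_2(k_j)\geq3^j$ in the tower of Lemma \ref{lem:tower}, while $|\Sigma|+e(k_j)$ is bounded. So \eqref{eq:product} follows from Lemma \ref{lem:tau}(1), Proposition \ref{prop:untwist} and Theorem \ref{th:unitary}.

If $k$ is totally real, choose an $S_4$-extension of $k$ which is disjoint from $L$, is split at $3$ and at $\Sigma$, and has a transposition as one of its complex conjugations. The actions of $S_4$ on points, on pairs and on partitions into two pairs give extensions $k^{(4)}$, $k^{(6)}$ and $k^{(3)}$. All three have complex places. Their permutation characters satisfy $1=\pi_4+\pi_3-\pi_6$. Multiplying by $W_L$ and applying \eqref{eq:product} over these three fields gives \eqref{eq:product} over $k$.

Now take $k=\Q$ and $F=\Q(\sqrt{-2})$. By $(*)$ there is a class $\xi\neq0$ which is trivial at $3$ and has $\Sigma=\emptyset$. Then Lemma \ref{lem:tau}(3) and \eqref{eq:product} give $\kappa=1$.

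Next, fix a local field with $q\equiv-1\pmod3$. By weak approximation and Krasner's lemma, it is the completion $k_v$ of a totally real field $k$ in which $3$ is unramified. Choose a totally real quadratic extension $F/k$ and a totally imaginary quadratic extension $k'/k$, both unramified at $3$ and inert at $v$. Let $\epsilon$ be the character of $k'/k$. By $(*)$ there is a totally real $S_3$-extension $L\supset F$, unramified at $3$, with $\Sigma=\{v\}$. For $Lk'/k'$ the set $\Sigma$ is empty. So, for large $j$,
\[
1=\tau_{k'}(W_{Lk'})=\tau_k(W_L)\,\tau_k(W_L\epsilon)=s(k_{v,j}),
\]
by \eqref{eq:product} and Lemma \ref{lem:tau}(3).

Thus the right-hand side of \eqref{eq:product} is $1$ for every $L/k$, once $j$ is large. We conclude by Lemma \ref{lem:tau}(2).
\end{proof}

By functoriality, the conjecture then also holds for the cyclic cubic extension $L/F$.

\subsection{Arbitrary Galois groups}

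\begin{theorem}\label{th:all}
Let $L/k$ be any Galois extension of number fields with $3$ unramified in $L/\Q$. Then $\tau_k(W)=1$ for every $3$-relation $W$ of its Galois group $G$.
\end{theorem}
\begin{proof}
By Solomon's induction theorem, an odd multiple of the trivial character is an integral combination of characters $\Ind_H^G1$, with $H$ an extension of a $2$-group by a cyclic group of odd order. Since $\tau_k$ takes values in $\{\pm1\}$, we may assume that $G$ is such a group. It then has a normal cyclic Sylow $3$-subgroup $P$.

Let $H\leq G$ be a subgroup not containing $P$. Let $P'\leq P$ contain $H\cap P$ with index $3$, and put $H'=HP'$. The group $H'$ acts on the three cosets of $H$ through $C_3$ or $S_3$. In the second case, let $H''$ be the kernel of the sign. According to the case, we have the $3$-relation
\[
\Ind_H^G1-3\Ind_{H'}^G1\qquad\text{or}\qquad\Ind_H^G1-\Ind_{H'}^G1-\Ind_{H''}^G1 .
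\]
The map $\tau_k$ is trivial on it, by Lemma \ref{lem:tau} and Theorem \ref{th:main}. Both $H'$ and $H''$ contain $P'$. So, modulo these relations, $W$ is a virtual character of $G/P$. That group has order prime to $3$, and its only $3$-relation is $0$.
\end{proof}

\begin{corollary}
Suppose that $G$ is $S_4$, $S_5$ or $S_3\times C_2^n$, and that $3$ is unramified in $L/\Q$. Then the $3$-part of $T\Omega(L/k)$ vanishes.
\end{corollary}
\begin{proof}
All characters of these groups are virtual permutation characters, so $\lambda$ takes values in $\Z_3^\times$. Each block of $\Z_3[G]$ is Morita equivalent to $\Z_3$ or to $\Z_3[S_3]$. The reduced norms of the units of $\Z_3[S_3]$ are the triples $(x,y,z)\in(\Z_3^\times)^3$ with $z\equiv xy\pmod 3$, where $z$ belongs to the character of degree two. For $\lambda$, this congruence is Theorem \ref{th:all} applied to the $3$-relation between the three characters of the block.
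\end{proof}

\begin{remark}
We have not treated extensions in which $3$ ramifies. The hypothesis is used for the classes $\nu_\sigma$ and formula \eqref{eq:symbol}, for the choice of $\Gamma_0$, and to ensure that the tori $T_a$ are anisotropic above $3$. Removing it would require further local classes at the places above $3$.
\end{remark}

\end{document}
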